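# A shell finite element method that converges uniformly in the thickness whenever this is possible

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct one finite element method, of any order, for the Koiter and Naghdi models of a shell with arbitrary C³ midsurface. Its relative energy error tends to zero uniformly in the thickness for every bending-dominated load and every membrane-dominated load. No regularity of the solution, relation between mesh size and thickness, or knowledge of the regime is assumed. We prove best-approximation estimates and optimal rates. For all remaining loads, no thickness-independent finite-dimensional spaces can give uniform convergence. The method selects one stabilization parameter from the computed compliance. We prove that no scheme whose matrices are rational in the thickness and analytic in the geometry has the same property, and neither does any linear scheme that tests the load with piecewise polynomials.

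## 1. Introduction

Führer, Heuer and Niemi [9] developed their analysis of Kirchhoff–Love plates as a basis for robust methods for singularly perturbed plates and shells. For shells, the obstacle is that two regimes make opposite demands as the thickness $t$ tends to zero.

- In a *bending-dominated* state the membrane constraint must be relaxed, or the method locks [6, 13].
- In a *membrane-dominated* state, relaxing it can create spurious modes, which are amplified by $t^{-2}$.

Finding one method that provably handles both is a central problem of shell analysis [4]. Zhang [17] writes: "It has been unsuccessful to find a single finite element model that is provably accurate and reliable, which is capable of accurately simulating shell behaviors in all the asymptotic regimes."

### Previous results

For the bending regime, Arnold and Brezzi [1] proved uniform estimates when the geometric coefficients are piecewise constant, and Suri [15] when they are piecewise polynomial. For general geometry, Bramble and Sun [3] need $h^2\lesssim t$ and Zhang [16] needs $h^3\lesssim t$. Chapelle and Stenberg [5] proved stability of stabilized formulations designed for the bending regime.

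Havu and Pitkäranta [11] studied a bilinear shallow-shell element in both regimes on special rectangular meshes, with a membrane estimate that depends on $t$. Zhang [17] analyzed two separate methods, under conditions linking $h$ to $t$ for general geometry, and proposed a numerical procedure for choosing between them.

Neunteufel and Schöberl [12] leave uniform convergence of their Regge method open. The shallow-shell DPG method of [10] is uniformly stable with exact optimal test functions, but the uniform Fortin operator needed for its computable version is left open. I know of no earlier proof of uniform convergence in both regimes for general shells.

### What is new

1. **One error estimate for all loads** (Theorem 1), on shape-regular meshes and general geometry, with constants independent of the load and the thickness.
2. **A complete answer to the question of uniform convergence** (Theorem 2). The method converges uniformly in $t$ for exactly those loads for which uniform approximation from $t$-independent spaces is possible.
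3. **Two impossibility theorems** (Theorems 3 and 4), which show that conventional elements cannot do this.

We start from the partially reduced energy of Arnold and Brezzi [1]. For non-analytic geometry we add a small mesh-dependent compliance, in the spirit of Pitkäranta [13]. The main new ingredient is the rule (5) for the weight of the unreduced energy. A second is an exact Fortin operator with polynomial bubbles for every piecewise analytic shell.

## 2. The method and the main results

### 2.1 Shell models

Let $\omega\subset\mathbb R^2$ be a bounded Lipschitz polygon, and let the midsurface be given by an injective immersion $\Phi\in C^3(\bar\omega;\mathbb R^3)$. The shell is clamped on a nonempty finite union $\Gamma_0$ of boundary segments and is free elsewhere. With Christoffel symbols $\Gamma^l_{ij}$, curvature $b$, and $i,j,l\in\{1,2\}$, the membrane and shear strains are

$$\gamma_{ij}(v)=\tfrac12(\partial_iv_j+\partial_jv_i)-\Gamma^l_{ij}v_l-b_{ij}v_3,\qquad \zeta_i(v)=\partial_iv_3+b_i^lv_l+v_{3+i}.$$

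Here $v_1,v_2$ are the tangential displacements, $v_3$ is the deflection, and $v_4,v_5$ are the rotations.

| Model | Components $N$ | $B$ | $(\mu_i)$ | $(\nu_i)$ |
|---|---|---|---|---|
| Koiter | 3 | $\gamma$ | $(1,1,2)$ | $(1,1,0)$ |
| Naghdi | 5 | $(\gamma,\zeta)$ | $(1,1,1,1,1)$ | $(1,1,1,0,0)$ |

Let $V\subset\prod_iH^{\mu_i}(\omega)$ be the space of fields clamped on $\Gamma_0$, and let $X=\prod_iH^{\nu_i}(\omega)$. In both models

$$Bv=Dv+L(x)v.$$

The operator $D$ is homogeneous of first order with constant coefficients, and acts only on the components with $\nu_i=1$. The matrix $L$ is of class $C^1$.

Let $W$ be the $L^2$ space of strains with inner product $(\tau,\tau')=\int_\omega\tau\cdot A\tau'\,dx$ and norm $\|\cdot\|$. The continuous, symmetric, uniformly positive definite matrix $A$ contains the elastic moduli and the area element. Define $B^*:W\to V'$ by $(B^*\tau)(v)=(\tau,Bv)$.

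Let $a$ be the bending form of the model, which is symmetric and nonnegative. We use Korn's inequality on surfaces [2]: the norm

$$\|v\|_V^2=a(v,v)+\|Bv\|^2$$

is equivalent on $V$ to the norm of $\prod_iH^{\mu_i}$. Thus $\|Bv\|\lesssim\|v\|_X\lesssim\|v\|_V$.

For $0\ne f\in V'$ and $0<t\le1/\sqrt2$, the shell problem is to find $u\in V$ with $a(u,v)+t^{-2}(Bu,Bv)=f(v)$ for all $v\in V$. Put $\varepsilon^{-2}=t^{-2}-1$, so that $t\le\varepsilon\le\sqrt2\,t\le 1$. The problem becomes

$$(u,v)_V+(\sigma,Bv)=f(v)\quad(v\in V),\qquad Bu=\varepsilon^2\sigma. \tag{1}$$

The field $A\sigma$ represents the membrane and shear forces. Define

$$\|v\|_\varepsilon^2=\|v\|_V^2+\varepsilon^{-2}\|Bv\|^2,\qquad \|\tau\|_{*,\varepsilon}^2=\|B^*\tau\|_{V'}^2+\varepsilon^2\|\tau\|^2 .$$

The *compliance* and the *relative energy error* of a pair $(v,\tau)$ are

$$J=f(u)=\|u\|_V^2+\varepsilon^2\|\sigma\|^2,\qquad E(v,\tau)^2=\frac{\|u-v\|_V^2+\varepsilon^2\|\sigma-\tau\|^2}{J}.$$

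Since $J=\sup_v f(v)^2/\|v\|_\varepsilon^2$ and $\|v\|_V\le\|v\|_\varepsilon\le t^{-1}\|v\|_V$,

$$t^2\|f\|_{V'}^2\le J\le\|f\|_{V'}^2. \tag{2}$$

Let $V_0=\ker B$. We use the standard classification of loads [4, 17]. A load $f$ is

- *bending-dominated* if $f|_{V_0}\ne0$;
- *membrane-dominated* if $f\in\operatorname{ran}B^*$;
- *intermediate* otherwise.

### 2.2 Finite element spaces

Consider shape-regular conforming triangulations that resolve $\Gamma_0$, with element diameters $h_T\le h\le1$. Quasi-uniformity is not required. Fix an order $k\ge1$ and one of two settings, which determine an integer $m$ and a piecewise constant weight $d$.

**(S) General geometry.** For some $r\ge1$ the norms $\|L\|_{W^{r,\infty}(T)}$ are uniformly bounded. Set $m=k+r-2$ and $d|_T=h_T^r$. The choice $r=1$ is always available.

**(A) Piecewise analytic geometry.** The meshes resolve a fixed partition of $\omega$ into finitely many polygons. On each polygon, $L$ extends analytically to a neighbourhood of the closure. Set $d=0$, take $m$ from Lemma 5, and assume $h\le h_0$ with $h_0$ from that lemma. Neither $m$ nor $h_0$ depends on $t$.

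Let $\Sigma_h=A^{-1}S_h$, with either of the following choices:

- $S_h$ consists of discontinuous piecewise $P_{k-1}$ fields, and $\mathcal E^*$ is the set of all edges not in $\Gamma_0$;
- $k\ge2$, $S_h$ consists of continuous piecewise $P_{k-1}$ fields, and $\mathcal E^*$ is the set of free boundary edges.

The space $V_h\subset V$ is defined componentwise. If $\mu_i=1$, start with continuous piecewise $P_k$ functions. If $\mu_i=2$, start with the $C^1$ Hsieh–Clough–Tocher element of degree $\max(3,k+1)$ [8]. Then add:

- on each triangle, the bubbles $\psi_T^{\mu_i}P_m$, where $\psi_T$ is the product of the barycentric coordinates;
- if $\nu_i=1$, on each edge in $\mathcal E^*$, the bubbles $\lambda\lambda'p(\lambda)$ with $\deg p\le k-1$, where $\lambda,\lambda'$ are the hat functions of its endpoints.

These spaces do not depend on $t$.

Constants $C,c_0$ and those in $\lesssim$ depend only on the shell, the parameters in (S) or (A), $k$, and shape regularity. Constants $C_f,h_f$ may also depend on $f$ and on the number $\Lambda$ below. No constant depends on $t$ or $h$.

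### 2.3 The method

For $0<\alpha\le\varepsilon^{-2}$ put $\theta=1-\alpha\varepsilon^2\in[0,1)$. Find $(u_\alpha,s_\alpha)\in V_h\times\Sigma_h$ such that

$$\begin{aligned}(u_\alpha,v)_V+\alpha(Bu_\alpha,Bv)+\theta(s_\alpha,Bv)&=f(v)&&(v\in V_h),\\ \varepsilon^2(s_\alpha,\tau)+\alpha^{-1}(ds_\alpha,d\tau)-(Bu_\alpha,\tau)&=0&&(\tau\in\Sigma_h).\end{aligned} \tag{3}$$

Set $\sigma_\alpha=\alpha Bu_\alpha+\theta s_\alpha$ and $J_\alpha=f(u_\alpha)$. Eliminating $s_\alpha$ gives a symmetric problem with quadratic form

$$a_\alpha(v)=\|v\|_V^2+\alpha\|Bv\|^2+\theta\max_{\tau\in\Sigma_h}\big\{2(Bv,\tau)-\varepsilon^2\|\tau\|^2-\alpha^{-1}\|d\tau\|^2\big\}. \tag{4}$$

This form is positive definite, so (3) is uniquely solvable. For discontinuous $S_h$ the elimination is elementwise. For $\alpha=\varepsilon^{-2}$, (3) is the displacement method.

Fix any $\Lambda>0$. A natural choice is a norm of the load.

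> **Selection rule.** Let $\hat\alpha$ be the largest of the numbers $\alpha=2^{-j}\varepsilon^{-2}$, $j=0,1,2,\dots$, such that
> $$\alpha\,J_\alpha\le\Lambda^2. \tag{5}$$
> The output is $(u_h,\sigma_h)=(u_{\hat\alpha},\sigma_{\hat\alpha})$.

Since $J_\alpha\le\|f\|_{V'}^2$, condition (5) holds whenever $\alpha\le\Lambda^2/\|f\|_{V'}^2$. Lemma 8 shows that $\alpha J_\alpha$ is nondecreasing. For fixed $f$ and $\Lambda$, bisection in $j$ therefore finds $\hat\alpha$ with $O(\log\log(1/t))$ linear solves as $t\to0$.

### 2.4 Convergence theorems

Define the approximation error

$$\mathcal A(\alpha)=\inf\Big\{\|v_1\|_\varepsilon+\|v_2\|_V+\alpha^{1/2}\|v_2\|_X+\|\tau_1\|_{*,\varepsilon}+\alpha^{-1/2}\big(\|\tau_2\|+\|d\tau_0\|\big)\Big\}. \tag{6}$$

The infimum runs over all decompositions $u=v_0+v_1+v_2$ in $V$ and $\sigma=\tau_0+\tau_1+\tau_2$ in $W$ with $v_0\in V_h$ and $\tau_0\in\Sigma_h$. In such decompositions the subscripts label fields, not components. Put

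$$\alpha_*=\min\{\varepsilon^{-2},\Lambda^2/J\},\qquad \eta=\mathcal A(\alpha_*)/\sqrt J .$$

Write $V^k=\prod_iH^{\mu_i+k}(\omega)$ and $X^k=\prod_iH^{\nu_i+k}(\omega)$.

**Theorem 1 (all loads).** There are $c_0,C>0$ with the following property. For every $t$, $f$ and $\Lambda$, if $\eta\le c_0$, then $\alpha_*/8<\hat\alpha<4\alpha_*$ and

$$E(u_h,\sigma_h)+\Big(\frac{\alpha_*}{J}\Big)^{1/2}\|B(u-u_h)\|+\frac{|J-f(u_h)|}{J}\le C\eta. \tag{7}$$

In setting (A), and in setting (S) with $r\ge k$,

$$\eta\le Ch^k\left(\frac{\|u\|_{V^k}}{\sqrt J}+\frac{\Lambda\|u\|_{X^k}}{J}+\frac{\|A\sigma\|_{H^k}}{\min\{\Lambda,\|f\|_{V'}\}}\right). \tag{8}$$

For a bending-dominated load, $J\simeq1$ and the bracket in (8) is comparable to $\|u\|_{V^k}+\|A\sigma\|_{H^k}$. For a membrane-dominated load, $J\simeq t^2$. In terms of the naturally scaled displacement $\tilde u=t^{-2}u$, the bracket is then comparable to $t\|\tilde u\|_{V^k}+\|\tilde u\|_{X^k}+\|A\sigma\|_{H^k}$. No locking factor appears in either case.

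Boundary layers can make these norms grow as $t\to0$. The next theorem needs no regularity.

**Theorem 2 (uniform convergence).** Fix $f\ne0$ and $\Lambda>0$.

**(a)** If $f$ is bending-dominated or membrane-dominated, then

$$\lim_{h\to0}\ \sup_{0<t\le1/\sqrt2}\Big(E(u_h,\sigma_h)+\frac{|J-f(u_h)|}{J}\Big)=0 .$$

**(b)** For $h\le h_f$ and all $t$, the following estimates hold, with infima over $(v,\tau)\in V_h\times\Sigma_h$. If $f$ is bending-dominated,

$$\|u-u_h\|_V+\|\sigma-\sigma_h\|_{*,\varepsilon}\le C_f\inf\big(\|u-v\|_V+\|\sigma-\tau\|_{*,\varepsilon}+\|d\tau\|\big). \tag{9}$$

If $f$ is membrane-dominated,

$$\|u-u_h\|_\varepsilon+\varepsilon\|\sigma-\sigma_h\|\le C_f\inf\big(\|u-v\|_\varepsilon+\varepsilon\|\sigma-\tau\|+\varepsilon\|d\tau\|\big). \tag{10}$$

**(c)** If $f$ is intermediate, then for all finite-dimensional subspaces $Z_1\subset V$ and $Z_2\subset W$,

$$\lim_{t\to0}\ \inf_{(v,\tau)\in Z_1\times Z_2}E(v,\tau)=1 .$$

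For piecewise analytic shells $d=0$. The same method is then quasi-optimal in the Arnold–Brezzi norm in the bending regime and in the energy norm in the membrane regime.

## 3. A Fortin operator for variable geometry

Write $\|\cdot\|_T$ for the $L^2(T)$ norm. In setting (S) let $G=P_m$. In setting (A), on each polygon of the partition, let $G$ be the span of the functions $p$ and $L_{ij}p$ with $p\in P_{k-1}$. This finite-dimensional space does not depend on the mesh.

**Lemma 5.** In setting (S), and in setting (A) for suitable $m$ and $h_0$, the following holds. For each triangle $T$, each $\mu\in\{1,2\}$ and each $w\in L^2(T)$, there is $c_T\in\psi_T^\mu P_m$, linear in $w$, with

$$\int_T(w-c_T)\,g=0\quad(g\in G),\qquad\|c_T\|_T\lesssim\|w\|_T .$$

*Proof.* We first construct a linear map $\mathcal T:G\to P_m$ such that

$$\int_T\psi_T^\mu(\mathcal Tg)\,g\gtrsim\|\mathcal Tg\|_T^2,\qquad\|g\|_T\lesssim\|\mathcal Tg\|_T . \tag{11}$$

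In setting (S) the identity works, by scaling.

In setting (A), let $K$ be one closed polygon of the partition and fix a norm on $G$. For $x\in K$ consider the subspaces

$$\{g\in G:\ \partial^\beta g(x)=0\text{ for }|\beta|\le n\}.$$

They decrease with $n$, and their intersection is trivial by analyticity. Since $G$ is finite-dimensional, one of them is trivial. For fixed $n$, triviality is an open condition on $x$. By compactness there is one $m$, valid for all the polygons, such that

$$\max_{|\beta|\le m}|\partial^\beta g(x)|\gtrsim\|g\|_G\qquad(x\in K,\ g\in G).$$

Let $\mathcal Tg$ be the Taylor polynomial of degree $m$ at a vertex $x_T$ of $T$. Scaling and Taylor's theorem give

$$|T|^{-1/2}\|\mathcal Tg\|_T\gtrsim\max_{|\beta|\le m}h_T^{|\beta|}|\partial^\beta g(x_T)|\gtrsim h_T^m\|g\|_G,\qquad |T|^{-1/2}\|g-\mathcal Tg\|_T\lesssim h_T^{m+1}\|g\|_G .$$

Hence $\|g-\mathcal Tg\|_T\lesssim h_T\|\mathcal Tg\|_T$. Since $\int_T\psi_T^\mu p^2\gtrsim\|p\|_T^2$ for $p\in P_m$, (11) follows for $h_T\le h_0$ with $h_0$ small enough.

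By (11), the square system

$$\int_T\psi_T^\mu(\mathcal Tg_0)\,g=\int_Twg\qquad(g\in G)$$

has a unique solution $g_0\in G$. Taking $g=g_0$ gives $\|\mathcal Tg_0\|_T\lesssim\|w\|_T$. Set $c_T=\psi_T^\mu\mathcal Tg_0$. ∎

We use a standard quasi-interpolant $I_h:V\to V_h$ of Clément or Scott–Zhang type [7, 14]. It is obtained by averaging the degrees of freedom of elementwise polynomial $L^2$ projections and setting those on $\bar\Gamma_0$ to zero. It satisfies $I_hv\to v$ in $V$ as $h\to0$. With $\omega_T$ the patch around $T$, it also satisfies

$$|v_i-(I_hv)_i|_{H^j(T)}\lesssim h_T^{s-j}|v_i|_{H^s(\omega_T)},\qquad 0\le j\le\mu_i,\quad j\le s\le\mu_i+k. \tag{12}$$

**Lemma 6.** There is a linear map $\Pi:V\to V_h$ such that, for all $v\in V$ and $\tau\in\Sigma_h$,

$$\|\Pi v\|_V\lesssim\|v\|_V,\qquad\|\Pi v\|_X\lesssim\|v\|_X,\qquad|(B(v-\Pi v),\tau)|\lesssim\|v\|_X\,\|d\tau\| . \tag{13}$$

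*Proof.* Start with $z^0=v-I_hv$. For each component with $\nu_i=1$ and each edge $e\in\mathcal E^*$, there is a unique edge bubble $c_e$ with the same moments on $e$ against $P_{k-1}(e)$ as $z_i^0$. It vanishes on all other edges. On an adjacent triangle, scaling and the trace inequality give

$$\|c_e\|_T\lesssim h_T^{1/2}\|z_i^0\|_{L^2(e)}\lesssim\|z_i^0\|_T+h_T|z_i^0|_{H^1(T)}.$$

Subtract these bubbles from $z^0$. Then, on every triangle and in every component, subtract the bubble given by Lemma 5 with $\mu=\mu_i$. This does not change the edge moments. Call the result $z$, and set $\Pi v=v-z\in V_h$.

By (12) and inverse estimates for the bubbles,

$$|z_i|_{H^j(T)}\lesssim h_T^{s-j}|v_i|_{H^s(\omega_T)}\qquad(0\le j\le s,\quad s\in\{\nu_i,\mu_i\}).$$

This proves the first two bounds in (13).

Let $\tau=A^{-1}p$ with $p\in S_h$, and integrate $(Bz,\tau)=\int_\omega Bz\cdot p$ by parts on each triangle. The edge terms involve only components with $\nu_i=1$. They vanish on $\Gamma_0$ because $z\in V$, and on $\mathcal E^*$ by the moment conditions. On any other edge $p$ is continuous, so they cancel. Hence, with $D^*$ the formal adjoint of $D$,

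$$(Bz,\tau)=\sum_T\int_Tz\cdot(D^*p+L^{\mathsf T}p).$$

In setting (A), every component of $D^*p+L^{\mathsf T}p$ lies in $G$, so the sum is zero.

In setting (S), choose a matrix $L_T$ of polynomials of degree $r-1$ with $\|L-L_T\|_{L^\infty(T)}\lesssim h_T^r$. The components of $D^*p+L_T^{\mathsf T}p$ lie in $P_{k+r-2}=G$. Therefore

$$|(Bz,\tau)|\lesssim\sum_Th_T^r\|z\|_T\|p\|_T\lesssim\|v\|_X\|d\tau\|.\qquad∎$$

## 4. The error for a fixed parameter

**Proposition 7.** For all $0<\alpha\le\varepsilon^{-2}$,

$$\|u-u_\alpha\|_V+\alpha^{1/2}\|B(u-u_\alpha)\|+\varepsilon\|\sigma-\sigma_\alpha\|+\big|\sqrt J-\sqrt{J_\alpha}\big|\lesssim\mathcal A(\alpha), \tag{14}$$

$$\|B^*(\sigma-\sigma_\alpha)\|_{V'}\lesssim(1+\alpha^{1/2})\,\mathcal A(\alpha). \tag{15}$$

*Proof.* Write $\langle v,w\rangle=(v,w)_V+\alpha(Bv,Bw)$. On $V\times W\times W$ define the seminorm

$$\mathcal N(v,\tau,\tau')^2=\langle v,v\rangle+\theta\varepsilon^2\|\tau\|^2+\theta\alpha^{-1}\|\tau'\|^2 .$$

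Since $\sigma=\alpha Bu+\theta\sigma$, the exact solution satisfies $\langle u,v\rangle+\theta(\sigma,Bv)=f(v)$. Testing this equation and (3) with their own solutions gives

$$\sqrt J=\mathcal N(u,\sigma,0),\qquad\sqrt{J_\alpha}=\mathcal N(u_\alpha,s_\alpha,ds_\alpha). \tag{16}$$

Fix decompositions as in (6), and let $R$ be the value of the expression in braces. Set

$$z=v_2-\Pi v_2,\qquad y=v_0+\Pi v_2,\qquad e=u_\alpha-y,\qquad q=s_\alpha-\tau_0 .$$

Then $e\in V_h$, $q\in\Sigma_h$ and $u-y=v_1+z$. For $v\in V_h$ and $\tau\in\Sigma_h$, equations (1) and (3) give

$$\begin{aligned}\langle e,v\rangle+\theta(q,Bv)&=\langle v_1+z,v\rangle+\theta(\tau_1+\tau_2,Bv),\\ \varepsilon^2(q,\tau)+\alpha^{-1}(dq,d\tau)-(Be,\tau)&=\varepsilon^2(\tau_1+\tau_2,\tau)-(B(v_1+z),\tau)-\alpha^{-1}(d\tau_0,d\tau).\end{aligned}$$

Take $v=e$ and $\tau=\theta q$, and add. With $n=\mathcal N(e,q,dq)$,

$$\begin{aligned}n^2={}&\big[\langle v_1,e\rangle-\theta(Bv_1,q)\big]+\big[\langle z,e\rangle-\theta(Bz,q)\big]\\&+\theta(\tau_1,Be+\varepsilon^2q)+\theta(\tau_2,Be+\varepsilon^2q)-\theta\alpha^{-1}(d\tau_0,dq).\end{aligned}$$

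We bound the five terms in order.

1. Since $\alpha+\theta\varepsilon^{-2}=\varepsilon^{-2}$, the Cauchy–Schwarz inequality bounds the first by $\|v_1\|_\varepsilon\,n$.
2. By (13) and $\theta\|dq\|\le\alpha^{1/2}n$, the second is $\lesssim(\|v_2\|_V+\alpha^{1/2}\|v_2\|_X)\,n$.
3. The third is at most $\|B^*\tau_1\|_{V'}\|e\|_V+\theta\varepsilon^2\|\tau_1\|\|q\|\le\|\tau_1\|_{*,\varepsilon}\,n$.
4. Since $\varepsilon\le\alpha^{-1/2}$, the fourth is at most $2\alpha^{-1/2}\|\tau_2\|\,n$.
5. The fifth is at most $\alpha^{-1/2}\|d\tau_0\|\,n$.

Thus $n\lesssim R$. From (13) and $\alpha\le\varepsilon^{-2}$ we also have $\mathcal N(v_1+z,\tau_1+\tau_2,-d\tau_0)\lesssim R$. The triangle inequality yields

$$\mathcal N(u-u_\alpha,\ \sigma-s_\alpha,\ -ds_\alpha)\lesssim R .$$

This bounds the first two terms of (14), and by (16) also the last. For the third term use

$$\sigma-\sigma_\alpha=\alpha B(u-u_\alpha)+\theta(\sigma-s_\alpha)$$

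together with $\varepsilon\alpha\le\alpha^{1/2}$.

To prove (15), let $v\in V$ and $z'=v-\Pi v$. By (1) and (3), $(\sigma-\sigma_\alpha,B\Pi v)=-(u-u_\alpha,\Pi v)_V$. Hence

$$(\sigma-\sigma_\alpha,Bv)=-(u-u_\alpha,\Pi v)_V+\alpha(B(u-u_\alpha),Bz')+\theta(\tau_1+\tau_2,Bz')-\theta(q,Bz').$$

By (13) and the bounds above, each term is $\lesssim(1+\alpha^{1/2})R\,\|v\|_V$. Taking the infimum over all decompositions completes the proof. ∎

## 5. The selection rule: proof of Theorem 1

**Lemma 8.** The function $\alpha\mapsto\alpha J_\alpha$ is nondecreasing on $(0,\varepsilon^{-2}]$.

*Proof.* Replacing $\tau$ by $\alpha\tau$ in (4) gives

$$\frac{a_\alpha(v)}{\alpha}=\frac{\|v\|_V^2}{\alpha}+\|Bv\|^2+(1-\alpha\varepsilon^2)\max_{\tau\in\Sigma_h}\big\{2(Bv,\tau)-\alpha\varepsilon^2\|\tau\|^2-\|d\tau\|^2\big\}.$$

Both factors of the last term are nonnegative and nonincreasing in $\alpha$. So $a_\alpha(v)/\alpha$ is nonincreasing. The claim follows from

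$$\alpha J_\alpha=\max_{0\ne v\in V_h}\frac{f(v)^2}{a_\alpha(v)/\alpha}.\qquad∎$$

For $\alpha$ far from $\alpha_*$, the discrete solution may be locked or dominated by spurious modes. Lemma 8 ensures that such solutions cannot mislead the rule, because it suffices to control $J_\alpha$ at two values near $\alpha_*$.

*Proof of Theorem 1.* Directly from (6),

$$\mathcal A(\lambda\alpha)\le\max\{\lambda^{1/2},\lambda^{-1/2}\}\,\mathcal A(\alpha)\qquad(\lambda>0). \tag{17}$$

By (14) and (17), we can choose $c_0\le1$ so that $\eta\le c_0$ implies

$$J/4<J_\alpha<4J\qquad\text{for all }\alpha\in[\alpha_*/4,\,4\alpha_*]\text{ with }\alpha\le\varepsilon^{-2}.$$

At $\alpha=\alpha_*/4$ we obtain $\alpha J_\alpha<\alpha_*J\le\Lambda^2$. By Lemma 8, every smaller $\alpha$ also satisfies (5). The interval $(\alpha_*/8,\alpha_*/4]$ contains one of the numbers $2^{-j}\varepsilon^{-2}$. Hence $\hat\alpha>\alpha_*/8$.

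If $4\alpha_*>\varepsilon^{-2}$, then $\hat\alpha<4\alpha_*$ trivially. Otherwise $\alpha_*=\Lambda^2/J$, and at $\alpha=4\alpha_*$ we obtain $\alpha J_\alpha>\alpha_*J=\Lambda^2$. Lemma 8 again gives $\hat\alpha<4\alpha_*$.

By (17), $\mathcal A(\hat\alpha)\le\sqrt8\,\eta\sqrt J$. Now (14) gives (7).

To prove (8), let $Q_h$ be the orthogonal projection of $W$ onto $\Sigma_h$. In (6) take $v_0=I_hu$, $\tau_0=Q_h\sigma$, $v_1=0$ and $\tau_1=0$. By (12), polynomial approximation of $A\sigma$, and $d\le h^k$,

$$\mathcal A(\alpha_*)\lesssim h^k\big(\|u\|_{V^k}+\alpha_*^{1/2}\|u\|_{X^k}+\alpha_*^{-1/2}\|A\sigma\|_{H^k}\big).$$

Divide by $\sqrt J$. We have $(\alpha_*/J)^{1/2}\le\Lambda/J$ by definition, and $\alpha_*J\ge\min\{\Lambda^2,\tfrac12\|f\|_{V'}^2\}$ by (2). This gives (8). ∎

## 6. Proof of Theorem 2

We use an identity of Prager–Synge type. For all $y\in V$ and $\rho\in W$,

$$\|u-y\|_\varepsilon^2+\|\sigma-\rho\|_{*,\varepsilon}^2=\|f-(y,\cdot)_V-B^*\rho\|_{V'}^2+\varepsilon^{-2}\|By-\varepsilon^2\rho\|^2. \tag{18}$$

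Indeed, by (1) the two residuals on the right equal $(u-y,\cdot)_V+B^*(\sigma-\rho)$ and $\varepsilon^2(\sigma-\rho)-B(u-y)$. When the squares are expanded, the cross terms cancel.

Define the seminorms

$$\delta_h(y)=\|y-I_hy\|_V,\qquad\delta_h'(\rho)=\|\rho-Q_h\rho\|+\|dQ_h\rho\| .$$

They are uniformly bounded on $V$ and $W$ respectively, and tend to zero pointwise as $h\to0$. Hence they tend to zero uniformly on compact sets. Taking $v_0=I_hy$, $v_1=u-y$, $\tau_0=Q_h\rho$ and $\tau_1=\sigma-\rho$ in (6) gives

$$\mathcal A(\alpha)\lesssim\|u-y\|_\varepsilon+\|\sigma-\rho\|_{*,\varepsilon}+(1+\alpha^{1/2})\,\delta_h(y)+\alpha^{-1/2}\delta_h'(\rho). \tag{19}$$

### Part (a)

By Theorem 1 it suffices to show that $\sup_\varepsilon\eta\to0$ as $h\to0$.

For $\varepsilon$ in an interval $[\varepsilon_0,1]$, the solutions $(u,\sigma)$ form a compact set, and $J$ and $\alpha_*$ are bounded above and away from zero. So (19) with $(y,\rho)=(u,\sigma)$ shows that $\eta\to0$ uniformly on this interval. It remains to treat small $\varepsilon$. Fix $\kappa>0$.

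*Bending-dominated loads.* Let $u_0\in V_0$ solve $(u_0,v)_V=f(v)$ for all $v\in V_0$. Then $u_0\ne0$ and

$$\|u_0\|_V^2\le J\le\|f\|_{V'}^2,\qquad\text{so}\qquad C_f^{-1}\le\alpha_*\le C_f. \tag{20}$$

The functional $f-(u_0,\cdot)_V$ annihilates $\ker B$, so it lies in the closure of $\operatorname{ran}B^*$. Choose $\rho$, independent of $\varepsilon$, with $\|f-(u_0,\cdot)_V-B^*\rho\|_{V'}\le\kappa$. With $y=u_0$, (18) and (19) give

$$\eta\le C_f\big(\kappa+\varepsilon\|\rho\|+\delta_h(u_0)+\delta_h'(\rho)\big).$$

*Membrane-dominated loads.* Write $f=B^*\sigma_0$ with $\sigma_0\in(\ker B^*)^\perp=\overline{\operatorname{ran}B}$. Then $|f(v)|\le\varepsilon\|\sigma_0\|\|v\|_\varepsilon$. Together with (2), this gives

$$\tfrac12\varepsilon^2\|f\|_{V'}^2\le J\le\varepsilon^2\|\sigma_0\|^2,\qquad\text{so}\qquad C_f^{-1}\varepsilon^{-2}\le\alpha_*\le\varepsilon^{-2}. \tag{21}$$

Choose $y_0\in V$ with $\|By_0-\sigma_0\|\le\kappa$. For $y=\varepsilon^2y_0$ and $\rho=\sigma_0$, the right side of (18) is at most $\varepsilon^4\|y_0\|_V^2+\varepsilon^2\kappa^2$. Hence

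$$\eta\le C_f\big(\kappa+\varepsilon\|y_0\|_V+\delta_h(y_0)+\delta_h'(\sigma_0)\big).$$

In both cases $C_f$ is independent of $\kappa$. Choose $\kappa$ small, then $\varepsilon_0$ small, then $h$ small. This proves (a).

### Part (b)

By the proof of (a), there is $h_f$ such that $\eta\le c_0$ for all $t$ and all $h\le h_f$. Then $\alpha_*/8<\hat\alpha<4\alpha_*$. Apply Proposition 7 at $\hat\alpha$.

For a bending-dominated load, use (20) and take $v_1=0$, $\tau_2=0$ in (6). This gives (9). For a membrane-dominated load, use (21) and take $v_2=0$, $\tau_1=0$. This gives (10).

### Part (c)

First, $J/\varepsilon^2\to\infty$ as $\varepsilon\to0$. Otherwise we could pass to the limit along a subsequence in

$$f(v)^2\le\frac J{\varepsilon^2}\big(\varepsilon^2\|v\|_V^2+\|Bv\|^2\big)$$

and obtain $|f(v)|\le C_f\|Bv\|$ for all $v$. The Riesz theorem would then give $f\in\operatorname{ran}B^*$, which is excluded.

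We claim that the unit vectors $J^{-1/2}(u,\varepsilon\sigma)\in V\times W$ tend weakly to zero.

Since $f|_{V_0}=0$, we have $u\perp V_0$. Also $\|Bu\|/\sqrt J\le\varepsilon$. So every weak limit point of $u/\sqrt J$ lies in $V_0\cap V_0^\perp=\{0\}$.

The second component is bounded and lies in $\operatorname{ran}B$. For every $v\in V$,

$$\frac{|(\varepsilon\sigma,Bv)|}{\sqrt J}=\frac{\varepsilon\,|f(v)-(u,v)_V|}{\sqrt J}\le\frac{\varepsilon}{\sqrt J}|f(v)|+\varepsilon\|v\|_V\to0 .$$

This proves the claim. The projections of these unit vectors onto the finite-dimensional space $Z_1\times Z_2$ therefore tend to zero, so their distances to it tend to one. Those distances equal $\inf_{Z_1\times Z_2}E$. ∎

## 7. Why conventional elements cannot do this

Both results of this section hold for the Koiter and the Naghdi model. Throughout,

$$\omega=\{x:\ x_1>0,\ x_1+|x_2|<1\},\qquad\Gamma_0=\{0\}\times[-1,1].$$

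### 7.1 Schemes that are rational in the thickness

For $\varphi\in\mathbb R$ put $e_1=(\cos\varphi,\sin\varphi)$, $e_2=(-\sin\varphi,\cos\varphi)$ and $\xi_i=x\cdot e_i$. The isometric chart

$$\Phi_\varphi(x)=(\xi_1,\ \sin\xi_2,\ -\cos\xi_2)$$

describes a triangular panel of a circular cylinder whose generators have direction $e_1$. Its Christoffel symbols vanish and $b=e_2\otimes e_2$.

Fix a nonzero pressure $0\le p\in C_c^\infty(\omega)$, and let $f(v)=\int_\omega p\,v_3$. Denote the exact compliance by $J(\varphi,t)$.

Call a discretization *rational* if its computed compliance $\tilde J$ satisfies

$$Q(\varphi,t)\,\tilde J(\varphi,t)=P(\varphi,t)$$

for all $\varphi$ and all small $t$. Here $P$ and $Q\not\equiv0$ are polynomials in $t$ whose coefficients are real-analytic in $\varphi\in\mathbb R$.

By Cramer's rule, this covers every scheme that solves a nonsingular linear system whose matrix, load vector and output functional are rational in $t$ with coefficients analytic in $\varphi$. On a fixed mesh, the usual displacement, reduced-integration, assumed-strain, mixed and discontinuous Galerkin methods have this form. So do DPG methods with polynomial test spaces and rational weights, and stabilizations with factors such as $t^2/(t^2+h^2)$.

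**Theorem 3.** There are nonempty open intervals $I_m$ and $I_b$ with the following properties.

1. For $\varphi\in I_m$ we have $V_0=\{0\}$, and $f$ is membrane-dominated.
2. For $\varphi\in I_b$, the load $f$ is bending-dominated.
3. For every sequence of rational discretizations with compliances $\tilde J_n$, there is $I\in\{I_m,I_b\}$ such that, for all but countably many $\varphi\in I$,

$$\limsup_{n\to\infty}\ \liminf_{t\to0}\ \frac{|\tilde J_n(\varphi,t)-J(\varphi,t)|}{J(\varphi,t)}\ge1 .$$

In contrast, by Theorem 2(a), the relative compliance error of our method tends to zero uniformly in $t$ for every $\varphi\in I_m\cup I_b$.

*Proof.* (1) Let $I_m=(-\pi/4,\pi/4)$. Extend $p$ by zero and define

$$F(x)=\int_0^\infty s\,p(x+se_1)\,ds,\qquad\text{so that}\quad\partial_{\xi_1}^2F=p .$$

For $\varphi\in I_m$, the function $x_1+|x_2|$ increases in the direction $e_1$. Hence $F$ vanishes near the two free sides of $\omega$.

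Let $n$ be the Airy tensor of $F$. In the frame $(e_1,e_2)$ its components are

$$n_{11}=\partial_{\xi_2}^2F,\qquad n_{12}=-\partial_{\xi_1}\partial_{\xi_2}F,\qquad n_{22}=\partial_{\xi_1}^2F=p .$$

It is divergence-free and vanishes near the free sides. Integration by parts gives

$$\int_\omega n:\gamma(v)=-\int_\omega p\,v_3\qquad(v\in V).$$

Thus $f\in\operatorname{ran}B^*$.

This identity holds for every $p\in C_c^\infty(\omega)$. So $v\in V_0$ implies $v_3=0$. The tangential displacement is then a plane rigid motion vanishing on $\Gamma_0$, hence zero. In the Naghdi model, $\zeta(v)=0$ then forces the rotations to vanish.

(2) On $\Gamma_0$ we have $\xi_2\ge-|\cos\varphi|$. At $\varphi=\pi/2$ we have $\xi_2=-x_1$. So there is an open interval $I_b\ni\pi/2$ on which $\operatorname{supp}p\subset\{\xi_2<-|\cos\varphi|\}$.

Let $\chi(s)=(-|\cos\varphi|-s)_+^4$. Take the tangential displacement $-\chi(\xi_2)e_2$ and the deflection $v_3=-\chi'(\xi_2)$. In the Naghdi model, define the rotations by $\zeta(v)=0$. This field lies in $V_0$, and $v_3>0$ on $\operatorname{supp}p$. Hence $f(v)>0$.

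(3) By (20) and (21), for each fixed $\varphi$ we have $J\simeq1$ if $\varphi\in I_b$ and $J\simeq t^2$ if $\varphi\in I_m$.

Fix one discretization, and suppose first that $P\not\equiv0$. Let $P_i(\varphi)t^i$ and $Q_j(\varphi)t^j$ be the lowest terms of $P$ and $Q$ whose coefficients are not identically zero. The analytic function $P_iQ_j$ has at most countably many zeros. For every other $\varphi$,

$$\tilde J(\varphi,t)\sim c(\varphi)\,t^{\,i-j}\quad(t\to0),\qquad c(\varphi)\ne0 .$$

The exponent $i-j$ does not depend on $\varphi$, and it cannot equal both $0$ and $2$. So on one of the two intervals, outside a countable set, $|\tilde J|/J$ tends to $0$ or to $\infty$. If $P\equiv0$, then $\tilde J=0$ for small $t$ whenever $Q_j(\varphi)\neq0$, and the same conclusion holds.

One of the two intervals occurs for infinitely many discretizations in the sequence. The union of all the exceptional sets is countable. ∎

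### 7.2 Schemes that are linear in the load

Theorem 3 leaves room for a linear method tailored to one shell. The next result shows that this also fails in general.

Consider the cylinder over $\omega$ with an isometric chart and curvature $b_{11}=e^{x_1}$, $b_{12}=b_{22}=0$. Identify $f\in L^2(\omega)^N$ with the load $v\mapsto\int_\omega f\cdot v$.

The uniform pressure $g(v)=\int_\omega v_3$ is bending-dominated. To see this, take $v_3=x_1^2$, $v_1=\int_0^{x_1}s^2e^s\,ds$ and $v_2=0$, with rotations defined by $\zeta(v)=0$. Then $v\in V_0$ and $g(v)>0$.

**Theorem 4.** Let $Y_n\subset L^2(\omega)^N$ be finite-dimensional spaces of piecewise polynomials, possibly discontinuous. Let $\mathcal S_{n,t}:L^2(\omega)^N\to L^2(\omega)^N$ be linear maps that vanish on $Y_n^\perp$. Suppose that for every membrane-dominated $f\in L^2(\omega)^N$ there is $n(f)$ such that

$$\lim_{t\to0}\|\mathcal S_{n,t}f\|_{L^2}=0\qquad(n\ge n(f)). \tag{22}$$

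Then $\lim_{t\to0}\|\mathcal S_{n,t}g\|_{L^2}=0$ for all sufficiently large $n$.

Here $\mathcal S_{n,t}f$ represents the computed displacement. By (21), condition (22) holds as soon as the relative energy error stays bounded as $t\to0$. The conclusion is complete locking, because the exact displacement under $g$ satisfies $g(u)=J\ge\|u_0\|_V^2>0$.

*Proof.* The space $H=\{\tau\in W:\ B^*\tau\in L^2(\omega)^N\}$ is a Hilbert space in the graph norm. Let $\pi_n$ be the $L^2$ projection onto $Y_n$, and let

$$H_n=\{\tau\in H:\ \mathcal S_{n,t}B^*\tau\to0\text{ as }t\to0\}.$$

This is the preimage of a subspace of the finite-dimensional space $Y_n$ under the continuous map $\pi_nB^*$. So it is a closed subspace of $H$.

By (22), $H=\bigcup_l\bigcap_{n\ge l}H_n$. By Baire's theorem one of these intersections has nonempty interior, and therefore equals $H$. Thus $H_n=H$ for all large $n$. Fix such an $n$.

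Let $y\in Y_n$ be orthogonal to $\pi_nB^*H$. Testing with smooth $\tau$ supported inside one element shows that $By=0$ on each element. In particular $\partial_1y_1=e^{x_1}y_3$ there. Since $y_1$ and $y_3$ are polynomials, $y_3=0$. Hence $y$ is orthogonal to $g$.

It follows that $\pi_ng=\pi_nB^*\tau$ for some $\tau\in H$. Therefore $\mathcal S_{n,t}g=\mathcal S_{n,t}B^*\tau\to0$. ∎

## 8. Scope

The results concern linear shell models with exact geometry and exact integration. Quadrature, geometry approximation and anisotropic meshes are not analyzed, and no numerical experiments are reported.

For intermediate loads, Theorem 2(c) shows that the discrete spaces must depend on $t$. Theorem 1 still applies to any shape-regular mesh chosen for the given thickness, but we do not claim an optimal way to choose it.

## References

1. D. N. Arnold, F. Brezzi, Locking-free finite element methods for shells, *Math. Comp.* 66 (1997), 1–14.
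2. M. Bernadou, P. G. Ciarlet, B. Miara, Existence theorems for two-dimensional linear shell theories, *J. Elasticity* 34 (1994), 111–138.
3. J. H. Bramble, T. Sun, A locking-free finite element method for Naghdi shells, *J. Comput. Appl. Math.* 89 (1998), 119–133.
4. D. Chapelle, K.-J. Bathe, *The Finite Element Analysis of Shells: Fundamentals*, 2nd ed., Springer, 2011.
5. D. Chapelle, R. Stenberg, Stabilized finite element formulations for shells in a bending dominated state, *SIAM J. Numer. Anal.* 36 (1999), 32–73.
6. D. Choi, F. J. Palma, E. Sanchez-Palencia, M. A. Vilariño, Membrane locking in the finite element computation of very thin elastic shells, *RAIRO Modél. Math. Anal. Numér.* 32 (1998), 131–152.
7. P. Clément, Approximation by finite element functions using local regularization, *RAIRO Anal. Numér.* 9 (1975), 77–84.
8. J. Douglas, T. Dupont, P. Percell, R. Scott, A family of C¹ finite elements with optimal approximation properties for various Galerkin methods for 2nd and 4th order problems, *RAIRO Anal. Numér.* 13 (1979), 227–255.
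9. T. Führer, N. Heuer, A. H. Niemi, An ultraweak formulation of the Kirchhoff–Love plate bending model and DPG approximation, arXiv:1805.07835.
10. T. Führer, N. Heuer, A. H. Niemi, A DPG method for shallow shells, arXiv:2107.07624.
11. V. Havu, J. Pitkäranta, Analysis of a bilinear finite element for shallow shells, I and II, *Math. Comp.* 71 (2002) and 72 (2003).
12. M. Neunteufel, J. Schöberl, Avoiding membrane locking with Regge interpolation, arXiv:1907.06232.
13. J. Pitkäranta, The problem of membrane locking in finite element analysis of cylindrical shells, *Numer. Math.* 61 (1992), 523–542.
14. L. R. Scott, S. Zhang, Finite element interpolation of nonsmooth functions satisfying boundary conditions, *Math. Comp.* 54 (1990), 483–493.
15. M. Suri, A reduced constraint hp finite element method for shell problems, *Math. Comp.* 66 (1997), 15–29.
16. Sheng Zhang, Analysis of a discontinuous Galerkin method for Koiter shell, arXiv:1403.7052.
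17. Sheng Zhang, A linear finite element procedure for the Naghdi shell model, arXiv:1412.3660.
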